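\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\A{{\cal A}}
\def\C{{\cal C}}
\def\D{{\cal D}}
\def\F{{\cal F}}
\def\K{{\cal K}}
\def\T{{\cal T}}
\def\X{{\cal X}}
\def\Y{{\cal Y}}
\def\eps{\varepsilon}
\def\supp{\mathop{\rm supp}}
\def\prf{\noindent{\em Proof :\ }}
\def\prfe{\hspace*{\fill}$\Box$\par\medskip}

\begin{document}

\title{Rotating discs in stellar dynamics---a proof of Toomre's stability criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Toomre's criterion of 1964 says that a rotating disc of stars is stable against axially symmetric perturbations if a certain local parameter $Q$ exceeds $1$ everywhere, and unstable if $Q<1$ somewhere. It was derived from a local approximation of the linearized equations. We prove it for the nonlinear flat Vlasov-Poisson system, with the sharp constant, in the regime of small velocity dispersion for which it was proposed. For arbitrary velocity dispersion we prove nonlinear stability whenever the smallest Jeans length in the disc exceeds the largest of Toomre's critical wavelengths. Stability is obtained by showing that the disc is a constrained local minimizer of an energy-Casimir functional.
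\end{abstract}

\section{Introduction}

The stars of a disc galaxy stay close to a plane and practically never collide. If the thickness of the disc is neglected, their density $f=f(t,x,v)\geq0$ on phase space, $x,v\in\R^2$, obeys the flat Vlasov-Poisson system
\begin{gather}
\partial_tf+v\cdot\nabla_xf-\nabla_x(U_f+V)\cdot\nabla_vf=0,\label{vlasov}\\
U_f(t,x)=-\int\frac{\rho_f(t,y)}{|x-y|}\,dy,\qquad \rho_f(t,x)=\int f(t,x,v)\,dv.\label{pot}
\end{gather}
Here $\rho_f$ is the surface density, and $V=V(r)$, $r=|x|$, is the given potential of a bulge or halo; $V=0$ is allowed. If the total potential $\Phi=U_f+V$ depends on $r$ only, then
\[
E=\tfrac12|v|^2+\Phi(r),\qquad L=x_1v_2-x_2v_1
\]
are constant along characteristics, which leads to steady states of the form $f_0=\phi(E,L)$. The dependence on $L$ lets the disc rotate. In observed discs the stars stay near circular orbits and oscillate about them with the epicyclic frequency $\kappa$, where
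\[
\kappa^2=\Phi''+3\Phi'/r .
\]
Their radial velocity dispersion $\sigma$ is small compared with the circular speed.

Whether such a disc breaks up into rings is decided in astrophysics by a criterion due to Toomre \cite{T}. Random motion should stabilize the wavelengths below the Jeans length $\lambda_J=\sigma^2/\rho$, and rotation those above $\lambda_T=4\pi^2\rho/\kappa^2$. Toomre froze the coefficients of the linearized equations, replaced the orbits by epicycles, and assumed Gaussian velocities. He found that no unstable wavelength is left if
\begin{equation}\label{toomre}
Q:=\frac{\sigma\kappa}{c_T\,\rho}>1,\qquad
c_T:=2\pi\max_{s>0}\frac{1-e^{-s^2}I_0(s^2)}{s}\approx3.36,
\end{equation}
with $I_0$ the modified Bessel function. This inequality has become a basic tool of galactic dynamics \cite{BT}. We are not aware of a proof that, imposed at every radius, it excludes growing modes of an actual steady state, let alone that it implies nonlinear stability. Nor do we know a proof of the converse. Both are given here. Since $c_T$ comes from the epicyclic approximation, the criterion is a statement about {\em cool} discs. For these, $\sigma$ and $\rho$ are of order $\eps\ll1$, $Q$ is of order $1$, and the rotation is balanced mainly by $V$. We also prove a criterion without any small parameter: a disc with $\sup\lambda_T<\inf\lambda_J$ is nonlinearly stable.

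Our starting point is the method by which Rein \cite{R} obtained stable flat steady states. One adds to the total energy a Casimir functional such that the sum $\D$ has $f_0$ as a critical point. Then
\begin{equation}\label{split}
\D(f)-\D(f_0)=d(f,f_0)+E_{\rm pot}(f-f_0),
\end{equation}
where $d\geq0$ measures the distance to $f_0$. The potential energy $E_{\rm pot}$ is negative, but it is compact even though the matter is concentrated in a plane. Stability follows once $f_0$ is known to be a minimizer. In \cite{R} this is so by construction, with the mass as the only constraint. For a cool disc this cannot be expected, since nearly all wavelengths exceed $\lambda_J$. We therefore minimize locally and use further conserved quantities $\iint\Gamma(f,L)$ as constraints. They carry the stabilizing effect of the rotation. Whether $f_0$ is a minimizer in this sense depends on a single number $\Lambda$, and the problem becomes to compute it.

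In Section 2 we define $\Lambda$ and prove that $\Lambda^2\leq\sup\lambda_T/\inf\lambda_J$. Section 3 shows that $f_0$ is a constrained local minimizer if $\Lambda<1$. Section 4 deduces stability, both for classical solutions and for suitable global weak ones. In Section 5 we show that $\Lambda>1$ produces a growing mode and, for smooth steady states, nonlinear instability. In the last section we construct cool discs with prescribed profiles and prove that $\Lambda\to1/\min Q$ as $\eps\to0$. This is Theorem~\ref{main}, our main result. As in Toomre's criterion itself, all perturbations are flat and axially symmetric. The marginal case $\min Q=1$ is not decided, and the required smallness of $\eps$ is not quantified.

It remains to place these results among earlier work. The variational theory of \cite{R} was continued in \cite{FR,F}, and in \cite{FRS} for discs coupled to a halo. These papers deal with global minimizers which are supported by random motion rather than by rotation. Rotating discs are computed numerically in \cite{AR}. In the astrophysics literature, energy principles like the condition $\Lambda<1$ appear on the linearized level in \cite{KM,K}, and the global modes of particular discs are found numerically; see \cite{PS} for recent work. Several of our tools are borrowed. The compactness argument in Section 3 is modeled on \cite{GR}. The use of $x\cdot v$ in Lemma~\ref{bounds} goes back to the Antonov bound for spherical systems, cf.\ \cite{KS,GL,LMR}. The continuation in the growth rate is taken from \cite{GL}, and the passage from linear to nonlinear instability from \cite{G}.

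\section{Preliminaries; an upper bound for $\Lambda$}

A function on $\R^4$ is axially symmetric if it is invariant under simultaneous rotations of $x$ and $v$. It then depends only on $r$, $w=x\cdot v/r$, and $L$. All phase space functions below are of this kind. The potential $V\in C^2(\R^2)$ is radial and bounded from below.

\smallskip
\noindent{\bf Assumptions on the steady state}: We have $f_0=\phi(E,L)\not\equiv0$, where $E$ is formed with $\Phi=V+U_0$, $U_0=U_{f_0}$, and:
\begin{itemize}
\item[(A1)] $\Phi\in C^2(\R^2)$ is radial, $0\leq\phi\in C(\R^2)$, and $\phi(E,L)=0$ for $E\geq E^*$, where $E^*<\liminf_{r\to\infty}\Phi(r)$.
\item[(A2)] On $\{\phi>0\}$ the derivative $\partial_E\phi$ exists and is continuous, negative, and bounded on bounded sets.
\item[(A3)] $\rho_0=\rho_{f_0}$ vanishes outside the disc $B_R$, and $\kappa^2>0$ on $[0,R]$.
\end{itemize}
The set $S=\{f_0>0\}$ is open, bounded, and invariant under the characteristic flow $Z^t$ of $\Phi$. We put $\phi'=\partial_E\phi(E,L)$ on $S$ and $\phi'=0$ elsewhere. Integration by parts in $w$ gives
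\begin{equation}\label{moments}
\int|\phi'|w^2dv=\rho_0,\qquad \int|\phi'|w^4dv=3\int f_0w^2dv .
\end{equation}
For $r\leq R$ we define
\[
\lambda_J:=\Bigl(\int|\phi'|\,dv\Bigr)^{-1}\in\,]0,\infty],\qquad \lambda_T:=\frac{4\pi^2\rho_0}{\kappa^2}.
\]
For a Gaussian, $|\phi'|=f_0/\sigma^2$, and $\lambda_J$ is the Jeans length from the introduction.

Let $\X$ be the completion of the radial test functions on $\R^2$ in the norm
\[
\|\psi\|_\X^2=\frac1{2\pi}\int|k|\,|\hat\psi(k)|^2dk,
\]
with the unitary Fourier transform. It embeds continuously into $L^4$ and compactly into $L^2_{\rm loc}$. Convolution with $1/|x|$ has the multiplier $2\pi/|k|$. Hence for $\rho_g\in L^{4/3}$,
\begin{equation}\label{dual}
(U_g,\psi)_\X=-\int\rho_g\psi\,dx,\qquad \|U_g\|_\X\leq C\|\rho_g\|_{4/3},
\end{equation}
and $E_{\rm pot}(g):=\frac12\int\rho_gU_g\,dx=-\frac12\|U_g\|_\X^2$. By duality, $\rho_g\mapsto U_g$ is compact from $L^2$ of any disc into $\X$.

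Let $\Y$ be the space of axially symmetric functions in $L^2(S,|\phi'|\,dv\,dx)$. Regarding $\psi(x)$ as a function on $S$ defines a compact map $\X\to\Y$. The flow $Z^t$ induces a unitary group on $\Y$ with skew-adjoint generator $\T=v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v$. Let $\Pi$ be the orthogonal projection in $\Y$ onto the functions of $(E,L)$, and define
\begin{equation}\label{Lambda}
\A(\psi):=\iint|\phi'|\,(\psi-\Pi\psi)^2dv\,dx,\qquad
\Lambda:=\max_{\|\psi\|_\X=1}\A(\psi).
\end{equation}
The maximum exists by compactness.

\begin{lemma}\label{orbits}
Along almost every characteristic in $S$, the radius $r(t)$ is non-constant and periodic, with period $T=T(E,L)$. The function $y=x\cdot v$ satisfies
\begin{equation}\label{yeq}
\ddot y+\kappa(r)^2y=0,
\end{equation}
and its consecutive zeros are $T/2$ apart. For $h\in\Y$, $\Pi h$ is the mean of $h$ over one period, and $\ker\T$ is the range of $\Pi$.
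\end{lemma}

\prf
Let $L\neq0$ and $\Psi_L=\Phi+L^2/(2r^2)$. Since $(r^3\Psi_L')'=r^3\kappa^2$, the function $\Psi_L$ has at most one critical point in $]0,R]$, a minimum. If $\phi(E,L)>0$, the set $\{\Psi_L\leq E\}$ lies in $]0,R[$. Thus, apart from circular orbits, a nonempty level curve $w^2/2+\Psi_L(r)=E$ is a single periodic orbit, on which $w$ vanishes exactly at the two turning points. The assertions on $\Pi$ now follow from the mean ergodic theorem. Finally, $\dot y=|v|^2-r\Phi'$ and $\ddot y=-(3\Phi'+r\Phi'')w$.
\prfe

\begin{lemma}\label{bounds}
For radial $\psi$ in $L^2_{\rm loc}$ or $H^1_{\rm loc}$ respectively,
\[
\A(\psi)\leq\int_{B_R}\frac{\psi^2}{\lambda_J}\,dx,\qquad
\A(\psi)\leq\frac1{4\pi^2}\int_{B_R}\lambda_T|\nabla\psi|^2dx .
\]
\end{lemma}

\prf
The first bound holds because $1-\Pi$ is an orthogonal projection. For the second we may assume that $\psi\in C^1$. Consider a characteristic between two consecutive zeros $t=0$ and $t=T/2$ of $y$, and let $k(t)=\int_0^t(\psi-\Pi\psi)\,ds$. Both halves of a period give the same mean of $\psi$, so $k$ vanishes at both ends. The zeros of $y$ are simple, and by (\ref{yeq}),
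\[
\int_0^{T/2}(\dot k^2-\kappa^2k^2)\,dt=\int_0^{T/2}\bigl(\dot k-k\dot y/y\bigr)^2dt\geq0 .
\]
Since $\ddot k=w\psi'$, it follows that
\[
\int\dot k^2dt=-\int k\,w\psi'\,dt\leq\Bigl(\int\dot k^2dt\Bigr)^{1/2}\Bigl(\int\frac{w^2\psi'^2}{\kappa^2}\,dt\Bigr)^{1/2}.
\]
This means that $\Pi\bigl((\psi-\Pi\psi)^2\bigr)\leq\Pi(w^2\psi'^2/\kappa^2)$. We integrate against $|\phi'|$ and use (\ref{moments}).
\prfe

The first bound is effective for short waves and the second for long ones. The norm of $\X$ lies halfway between them.

\begin{theorem}\label{exact}
Under the assumptions (A1)--(A3), $\ \Lambda^2\leq\sup\lambda_T/\inf\lambda_J$.
\end{theorem}

\prf
Let $\Lambda>0$, and let $\psi$ be a maximizer in (\ref{Lambda}). Then
\[
\Lambda(\psi,\chi)_\X=\int q\chi\,dx,\quad\chi\in\X,\qquad\mbox{where}\quad q=\int|\phi'|(\psi-\Pi\psi)\,dv .
\]
By the Cauchy-Schwarz inequality in $v$, $\|q\|_2^2\leq\A(\psi)/\inf\lambda_J$. Since $q$ is radial, the identity above says that $\Lambda|k|\hat\psi=2\pi\hat q$. Hence $\nabla\psi\in L^2$, and by Lemma~\ref{bounds},
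\[
\Lambda^2\|\nabla\psi\|_2^2=4\pi^2\|q\|_2^2\leq\frac{\sup\lambda_T}{\inf\lambda_J}\,\|\nabla\psi\|_2^2 .
\]
\prfe

\section{Local minimizers of $\D$}

We first construct the Casimir functional which belongs to $f_0$. Without changing $f_0$ we may assume that $\phi=0$ for large $|L|$. Let $E_*=\inf\Phi-1$ and $F(L)=\phi(E_*,L)$. For $0<s\leq F(L)$ let $e(s,L)\in[E_*,E^*[$ be the unique solution of $\phi(e,L)=s$. For $s>F(L)$ let $e(s,L)=E_*+F(L)-s$. By (A2), $\partial_se\leq-c<0$, and $|e(s,L)|\leq C+s$. With $E_0(L):=e(0+,L)\leq E^*$ we have
\[
e(f_0,L)=E\ \mbox{ on }S,\qquad E>E_0(L)\ \mbox{ a.~e.\ on }\R^4\setminus S;
\]
note that for fixed $r$ and $L$, the equality $E=E_0(L)$ holds for at most two values of $w$. Let $\F$ be the set of axially symmetric $f\geq0$ for which
\[
\|f\|_*:=\|f\|_2+\iint(1+|v|^2+|V|)\,|f|\,dv\,dx
\]
is finite. On $\F$ we define the energy and the energy-Casimir functional by
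\begin{align*}
H(f)&=\iint\bigl(\tfrac12|v|^2+V\bigr)f\,dv\,dx+E_{\rm pot}(f),\\
\D(f)&=H(f)-\iint\!\int_0^{f}e(s,L)\,ds\,dv\,dx .
\end{align*}
Then (\ref{split}) holds with
\[
d(f,f_0)=\iint\!\int_{f_0}^f\bigl(E-e(s,L)\bigr)\,ds\,dv\,dx .
\]
For the constraints we fix functions $\beta_j\in C^1_c(]0,\infty[\times\R)$, $j\geq1$, which are dense in $C_c(]0,\infty[\times\R)$ in the supremum norm, and put
\[
\C_j(f)=\iint\!\int_0^f\beta_j(s,L)\,ds\,dv\,dx .
\]

\begin{lemma}\label{dest}
We have
\begin{equation}\label{interp}
\|\rho_g\|_{3/2}\leq C\|g\|_2^{2/3}\,\bigl\||v|^2g\bigr\|_1^{1/3},\qquad \|U_g\|_\X\leq C\|g\|_*,
\end{equation}
and $\D$ and $\C_j$ are continuous with respect to $\|\cdot\|_*$. There is a ball $M\subset\R^4$ containing $S$ such that for $f\in\F$ and $d=d(f,f_0)$,
\begin{equation}\label{dlower}
\|f-f_0\|_2^2+\iint_{\R^4\setminus S}(E-E_0(L))f+\iint_{\R^4\setminus M}(1+|v|^2+|V|)f\leq Cd .
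\end{equation}
In particular, $\|f-f_0\|_*\leq C(\sqrt d+d)$.
\end{lemma}

\prf
For every $P>0$, $|\rho_g|\leq CP\|g(x,\cdot)\|_2+P^{-2}\int|v|^2|g|\,dv$. Optimizing in $P$ and integrating gives the first estimate in (\ref{interp}). Interpolation with $L^1$ and (\ref{dual}) give the second one. Together with $|e|\leq C+s$ this implies the continuity. The first two terms in (\ref{dlower}) are controlled because $\partial_se\leq-c$. For the third we use that by (A1), $E-E^*\geq c(1+|v|^2+|V|)$ outside a large ball.
\prfe

\begin{theorem}\label{minim}
Let $\Lambda<1$. Then there exists an integer $n\geq2$ such that every $f\in\F$ with $\|U_f-U_0\|_\X\leq1/n$ satisfies
\[
d(f,f_0)\leq n\bigl(\D(f)-\D(f_0)\bigr)+n^2\sum_{j=1}^n|\C_j(f)-\C_j(f_0)|^2 .
\]
In particular, $f_0$ is a strict local minimizer of $\D$ under finitely many Casimir constraints.
\end{theorem}

\prf
Suppose that for each $n\geq2$ there is a counterexample $f_n$. Put $d_n=d(f_n,f_0)$ and $W_n=\frac12\|U_{f_n}-U_0\|_\X^2$. Then $d_n>0$, and by (\ref{split}),
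\[
(n-1)d_n+n^2\sum_{j\leq n}|\C_j(f_n)-\C_j(f_0)|^2<nW_n .
\]
Thus $d_n\to0$, and $W_n\leq Cd_n$ by Lemma~\ref{dest}. Consequently,
\begin{equation}\label{contra}
\liminf W_n/d_n\geq1,\qquad \C_j(f_n)-\C_j(f_0)=o(\sqrt{d_n})\ \mbox{ for each }j .
\end{equation}
Let $g_n=(f_n-f_0)/\sqrt{d_n}$. By (\ref{dlower}) we may assume that $g_n\rightharpoonup g$ weakly in $L^2$ and $f_n\to f_0$ a.~e. Outside $S$ we have $g_n\geq0$ and $\iint(E-E_0(L))g_n\leq C\sqrt{d_n}$, so $g=0$ there.

\smallskip\noindent{\em The potential energy converges:}
The spatial densities of $1_Mg_n$ have a common compact support and converge weakly in $L^2$ to $\rho_g$. Their potentials therefore converge to $U_g$ in $\X$. The spatial densities of $(1-1_M)g_n$ tend to zero in $L^1\cap L^{3/2}$, by (\ref{dlower}) and (\ref{interp}). Hence $U_{g_n}\to U_g$ in $\X$, and (\ref{contra}) gives
\begin{equation}\label{big}
\|U_g\|_\X^2\geq2 .
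\end{equation}

\noindent{\em The limit $\tilde g=g/|\phi'|$ satisfies $\|\tilde g\|_\Y^2\leq2$:}
On $S$ we have $\partial_se(f_0,L)=1/\phi'$. So the integrand of $d_n$ equals $\frac12a_n^2(f_n-f_0)^2$ there, with $a_n\to|\phi'|^{-1/2}$ a.~e. Let $S'\subset S$ be a set on which this convergence is uniform and the limit is bounded. Then $a_ng_n\rightharpoonup|\phi'|^{-1/2}g$ in $L^2(S')$, so that $\iint_{S'}g^2/|\phi'|\leq2$. By Egorov's theorem such sets exhaust $S$.

\smallskip\noindent{\em The limit satisfies $\Pi\tilde g=0$:}
By Taylor's formula,
\[
\C_j(f_n)-\C_j(f_0)=\sqrt{d_n}\iint\beta_j(f_0,L)\,g_n\,dv\,dx+O(d_n).
\]
Thus $\iint\beta_j(f_0,L)\,g=0$ for all $j$, and the image of the measure $g\,dv\,dx$ under the map $(f_0,L)$ vanishes. Since $E=e(f_0,L)$ on $S$, the function $\tilde g$ is orthogonal in $\Y$ to all bounded Borel functions of $(E,L)$.

\smallskip
With (\ref{dual}) we conclude that
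\[
\|U_g\|_\X^2=-(\tilde g,U_g-\Pi U_g)_\Y\leq\sqrt{2\A(U_g)}\leq\sqrt{2\Lambda}\,\|U_g\|_\X .
\]
Since $\Lambda<1$, this contradicts (\ref{big}).
\prfe

\section{Dynamical stability}

By a classical solution we mean an axially symmetric $C^1$ solution of (\ref{vlasov}), (\ref{pot}) whose support is bounded on compact time intervals. By a weak solution we mean a distributional solution $f\geq0$ which is weakly continuous in time, bounded in $L^1\cap L^\infty$, and has bounded kinetic energy. In that case $\rho_f$ is bounded in $L^2$, because $\rho_f^2\leq C\|f\|_\infty\int|v|^2f\,dv$. Hence so is $\nabla U_f$, and the equation makes sense. Global weak solutions of the flat system were obtained in \cite{D}.

\begin{theorem}\label{stab}
Let (A1)--(A3) hold and let $\Lambda<1$, which is true in particular if $\sup\lambda_T<\inf\lambda_J$. Then for every $\eta>0$ there is $\delta>0$ with the following property. If $f^\circ\in\F\cap C^1_c(\R^4)$ and $\|f^\circ-f_0\|_*<\delta$, then every classical solution with $f(0)=f^\circ$ satisfies
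\[
\|f(t)-f_0\|_*\leq\eta
\]
as long as it exists. Moreover, there is a weak solution with $f(0)=f^\circ$ which satisfies this estimate for all $t\geq0$.
\end{theorem}

\prf
A classical solution conserves $H$. Since the force is central, it also conserves $\iint\Gamma(f,L)$ for every $\Gamma\in C^1$ with $\Gamma(0,\cdot)=0$. Hence it conserves the image of Lebesgue measure on $\{f\neq0\}$ under $(f,L)$. Thus $f(t)\in\F$, and $\D$ and all $\C_j$ are constant. As long as $\|U_{f(t)}-U_0\|_\X\leq1/n$, Theorem~\ref{minim} and Lemma~\ref{dest} bound $\|f(t)-f_0\|_*$ by a quantity which tends to zero with $\delta$. For small $\delta$ this quantity is at most $\eta$, and it implies that $\|U_{f(t)}-U_0\|_\X\leq1/(2n)$. The latter norm is continuous in $t$, and the first assertion follows.

Now replace the kernel $1/|x|$ by $(|x|^2+\alpha^2)^{-1/2}$, which has the multiplier $2\pi e^{-\alpha|k|}/|k|$. This kernel has bounded derivatives and $V$ is bounded from below. So the modified system has a global classical solution $f^\alpha$ with datum $f^\circ$. It conserves the Casimir functionals and the modified energy $H^\alpha$. Since the kernel was decreased,
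\[
H(f^\alpha(t))\leq H^\alpha(f^\alpha(t))=H^\alpha(f^\circ)\to H(f^\circ),\qquad\alpha\to0 .
\]
The argument above needs only an upper bound for $H$. It therefore gives $\|f^\alpha(t)-f_0\|_*\leq\eta$ for all $t\geq0$ and all small $\alpha$.

In particular, the spatial densities and the self-consistent forces are bounded in $L^\infty_tL^2_x$. By the equation, $f^\alpha$ is equicontinuous in $t$ with values in distributions. Along a subsequence, $f^\alpha(t)\rightharpoonup f(t)$ in $L^2$ for every $t$. By the bound on the kinetic energy the spatial densities converge weakly to $\rho_f$, so the forces converge weakly to $-\nabla U_f$.

We now use the averaging lemma of \cite{DL}: if $f^\alpha$ and $h^\alpha$ are bounded in $L^2_{\rm loc}$ and $(\partial_t+v\cdot\nabla_x)f^\alpha=\mbox{div}_vh^\alpha$, then $\int f^\alpha\chi(v)\,dv$ is bounded in $H^{1/4}_{\rm loc}$ for every test function $\chi$. These averages thus converge strongly in $L^2_{\rm loc}$, and we can pass to the limit in the nonlinear term. The estimate survives by weak lower semicontinuity.
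\prfe

\section{Instability}

A perturbation $g=f-f_0$ satisfies
\begin{equation}\label{pert}
\partial_tg+\T g-\phi'\,\T U_g=\nabla U_g\cdot\nabla_vg .
\end{equation}
A growing mode is a nontrivial solution $e^{\mu t}g(x,v)$, with $\mu>0$ and $g\in L^2(S)$, of this equation with the right hand side dropped. For $\psi\in\X$ and $\mu>0$ the function
\begin{equation}\label{gmu}
g=\phi'\bigl(\psi-\mu(\mu+\T)^{-1}\psi\bigr)
\end{equation}
solves $(\mu+\T)g=\T(\phi'\psi)$. We put $\K_\mu\psi:=U_g$. Since $\phi'$ is invariant under the flow, a nontrivial fixed point of $\K_\mu$ yields a growing mode.

\begin{lemma}\label{K}
If $\Lambda>1$, there is $\mu_0>0$ such that $1$ is an eigenvalue of $\K_{\mu_0}$ on $\X$, and $\|\K_\mu\|<1$ for $\mu>\mu_0$.
\end{lemma}

\prf
By (\ref{dual}), $(\K_\mu\psi,\chi)_\X=(\psi-\mu(\mu+\T)^{-1}\psi,\chi)_\Y$. The reflection $w\mapsto-w$ is unitary on $\Y$, fixes $\psi$ and $\chi$, and turns $\T$ into $-\T$. Averaging over both signs gives
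\[
(\K_\mu\psi,\chi)_\X=\bigl((1-\mu^2(\mu^2-\T^2)^{-1})\psi,\chi\bigr)_\Y .
\]
By the spectral theorem the operator on the right is nonnegative and depends continuously on $\mu$. It converges strongly to $0$ as $\mu\to\infty$, and by Lemma~\ref{orbits} to $1-\Pi$ as $\mu\to0$. Since the map $\X\to\Y$ is compact, $\K_\mu$ is compact, symmetric, and nonnegative, and it converges in norm in both limits. Its largest eigenvalue $\|\K_\mu\|$ thus passes continuously from $\Lambda$ to $0$. Let $\mu_0$ be the largest $\mu$ at which it equals $1$.
\prfe

We call the steady state smooth if $\phi$, $\Phi$, and $V$ are $C^\infty$. In that case $\phi'$ is smooth and supported in the compact invariant set $\overline S$. Let $H^s_S$, $s=0,1,\ldots,\infty$, denote the axially symmetric functions in $H^s(\R^4)$ with support in $\overline S$.

\begin{lemma}\label{reg}
Let $f_0$ be smooth and $\Lambda>1$. Then the growing mode from Lemma~\ref{K} lies in $H^\infty_S$. For $\mu>\mu_0$ and $h\in H^\infty_S$, the equation $(\mu+\T)g-\phi'\T U_g=h$ has a solution $g\in H^\infty_S$.
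\end{lemma}

\prf
We first show that $|DZ^t(z)|$ grows at most polynomially for each $z\in\overline S$. For $z=0$ and for circular orbits this follows from the linearized equations of motion, since $\kappa^2>0$. For any other $z$ there are a time $\tau>0$ and a rotation $A$ with $AZ^\tau(z)=z$. The derivative of $AZ^\tau$ at $z$ is symplectic and fixes the Hamiltonian vector fields of $E$ and $L$, which span a Lagrangian plane. Hence all its eigenvalues equal $1$, and the claim follows.

Given $\eta>0$, each $z\in\overline S$ therefore has a time $t_z\geq1$ such that $|DZ^{-t_z}|<e^{\eta t_z}$ near $z$. We cover $\overline S$ by finitely many such neighborhoods and use the chain rule. This gives $|DZ^{-t}|\leq Ce^{\eta t}$ on $\overline S$ for $t\geq0$. Differentiating the variational equation, and using that $\eta$ is arbitrary, we obtain the same bound for derivatives of any order. It follows that
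\[
(\mu+\T)^{-1}h=\int_0^\infty e^{-\mu t}\,h\circ Z^{-t}\,dt
\]
is bounded on $H^s_S$ for every $\mu>0$ and every finite $s$.

For $\mu>\mu_0$ we solve $(1-\K_\mu)\psi=U_{(\mu+\T)^{-1}h}$ in $\X$ and put
\[
g=\phi'\psi-\mu(\mu+\T)^{-1}(\phi'\psi)+(\mu+\T)^{-1}h\in H^0_S .
\]
Then $U_g=\psi$, and $g$ solves the equation. If $g\in H^s_S$, then $\psi\in H^{s+1}_{\rm loc}$, and the formula shows that $g\in H^{s+1}_S$. The same induction with $h=0$ applies to the growing mode.
\prfe

\begin{theorem}\label{instab}
Let (A1)--(A3) hold and let $\Lambda>1$. Then there is a growing mode $e^{\mu_0t}g_1$. If $f_0$ is smooth, there is a classical solution $f\geq0$ on an interval $]-\infty,t_*]$, supported in a fixed compact set, such that
\[
f(t)=f_0+e^{\mu_0t}g_1+O(e^{2\mu_0t})\quad\mbox{in }H^4(\R^4),\qquad t\to-\infty .
\]
In particular, $f_0$ is nonlinearly unstable: data arbitrarily close to $f_0$ in $\|\cdot\|_*$ evolve into a fixed state different from $f_0$.
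\end{theorem}

\prf
The first assertion is Lemma~\ref{K}. In the smooth case we use Lemma~\ref{reg} to define $g_j\in H^\infty_S$, $j\geq2$, by
\[
(j\mu_0+\T)g_j-\phi'\T U_{g_j}=\sum_{i=1}^{j-1}\nabla U_{g_i}\cdot\nabla_vg_{j-i}.
\]
By (\ref{pert}), the function $f^N=f_0+\sum_{j\leq N}e^{j\mu_0t}g_j$ solves (\ref{vlasov}) up to an error ${\cal R}^N$ with $\|{\cal R}^N(t)\|_{H^4}\leq C_Ne^{(N+1)\mu_0t}$ for $t\leq0$.

Fix $E'$ with $E^*<E'<\liminf_{r\to\infty}\Phi$. For $h$ supported in a given compact set, such as $\{E\leq E'\}$, we have $\|\nabla U_h\|_{H^s}\leq C\|h\|_{H^s}$. No derivative is lost, so the usual iteration, bounded in $H^4$ and contracting in $L^2$, gives unique local solutions for compactly supported $H^4$ data of arbitrary sign. They extend as long as the $H^4$ norm and the support stay bounded.

Let $f$ be the solution with $f(-m)=f^N(-m)$ for a large integer $m$, and let $h=f-f^N$. Then
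\[
\partial_th+v\cdot\nabla_xh-\nabla(V+U_f)\cdot\nabla_vh=\nabla U_h\cdot\nabla_vf^N-{\cal R}^N .
\]
As long as $\|h\|_{H^4}\leq1$, $\|f^N-f_0\|_{H^5}\leq1$, and $\supp f\subset\{E\leq E'\}$, the $H^4$ energy estimate gives
\[
\frac d{dt}\|h\|_{H^4}\leq C_0\|h\|_{H^4}+C_Ne^{(N+1)\mu_0t},
\]
with $C_0$ independent of $N$ and $m$. We fix $N\geq1$ with $(N+1)\mu_0>C_0$. Then $\|h(t)\|_{H^4}\leq Ce^{(N+1)\mu_0t}$. Along the characteristics in the support of $f$,
\[
|\dot E|=|v\cdot\nabla(U_f-U_0)|\leq Ce^{\mu_0t}.
\]
Hence the three conditions persist on $[-m,t_*]$ for some $t_*$ independent of $m$.

As $m\to\infty$, a subsequence converges in $H^s$, $3<s<4$, locally uniformly in $t$. The limit is a classical solution on $]-\infty,t_*]$ with the stated expansion. It is constant along characteristics and tends uniformly to $f_0$ as $t\to-\infty$. Therefore it is nonnegative.
\prfe

\section{Cool discs; Toomre's criterion}

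Let $\Phi\in C^2(\overline B_R)$ be radial with $\kappa^2>0$. Since $(r^3\Phi')'=r^3\kappa^2$, the angular velocity $\Omega=\sqrt{\Phi'/r}$ of the circular orbits is positive. We put $\gamma=2\Omega/\kappa$ and note that $\gamma(0)=1$. Let $\Sigma\geq0$ and $\sigma>0$ be continuous radial functions, with $\Sigma\not\equiv0$ and $\Sigma=0$ for $r\geq R$. Finally, let $G(u)=(2\pi)^{-1}e^{-|u|^2/2}$, $u\in\R^2$.

\smallskip
\noindent{\bf Definition}: Steady states $f_\eps=\phi_\eps(E,L)$ with total potentials $\Phi_\eps$, which satisfy (A1)--(A3) with this $R$, form a {\em cool family} with profiles $\Phi,\Sigma,\sigma$ if the following holds as $\eps\to0$.
\begin{itemize}
\item[(C1)] $\Phi_\eps\to\Phi$ in $C^2(\overline B_R)$.
\item[(C2)] Introduce $u\in\R^2$ by $w=\eps\sigma u_1$ and $L/r=r\Omega_\eps+\eps\sigma u_2/\gamma$, and define $m_\eps(x,u)$ by $m_\eps\,du=\eps|\phi_\eps'|\,dv$. Then
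\[
\sup_{0<|x|\leq R}\int(1+|u|^4)\,\Bigl|m_\eps(x,u)-\frac{\Sigma}{\sigma^2}\,G(u)\Bigr|\,du\to0 .
\]
\end{itemize}

\noindent{\bf Remark:} Condition (C2) expresses Toomre's assumption of a Gaussian (Schwarzschild) velocity distribution. By (\ref{moments}), the surface density of $f_\eps$ is $\eps(\Sigma+o(1))$. Where $\Sigma>0$, its radial velocity dispersion is $\eps(\sigma+o(1))$. So the parameter in (\ref{toomre}) converges there to
\[
Q(r)=\frac{\sigma(r)\,\kappa(r)}{c_T\,\Sigma(r)} ,
\]
and we put $Q=\infty$ where $\Sigma=0$.
\smallskip

The next lemma, based on the ansatz of Shu \cite{S}, provides cool families for essentially arbitrary smooth profiles. As is customary, the rotation curve is prescribed, and the halo supplies the part of the force which the disc does not. Theorem~\ref{main} applies to any cool family, however it was obtained.

\begin{lemma}\label{exist}
Let $\Phi,\Sigma,\sigma\in C^\infty(\R^2)$ be radial, with $\kappa^2>0$, $\sigma>0$, $\Sigma\geq0$, $\Sigma(0)>0$, and $\supp\Sigma\subset B_R$. Then there is a cool family of smooth steady states with these profiles, with $\Phi_\eps=\Phi$, and with external potentials $V_\eps=\Phi+O(\eps)$.
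\end{lemma}

\prf
A smooth radial function is a smooth function of $r^2$. The angular momentum $\ell=r^2\Omega$ of the circular orbits satisfies $d\ell/d(r^2)=\kappa^2/(4\Omega)>0$. Hence
\[
E_c=\Phi+\tfrac12r^2\Omega^2,\qquad A=\frac{\gamma\Sigma}{2\pi\sigma^2},\qquad \tilde\sigma=\sigma
\]
are smooth functions of $L=\ell(r)\in[0,\ell(R)]$, and $dE_c/dL=\Omega$. We extend them smoothly to $\R$ in such a way that $A\geq0$, $\supp A\subset[-1,\ell(R)[$, $\tilde\sigma>0$, and $E_c(L)<\Phi(0)$ for $L<0$. Let $\zeta$ be smooth and non-increasing, with $\zeta=1$ on $]-\infty,1]$ and $\zeta=0$ on $[2,\infty[$. We put
\[
\phi_\eps(E,L)=\eps^{-1}A(L)\,e^{-s}\zeta(\eps s),\qquad s=\frac{E-E_c(L)}{\eps^2\tilde\sigma(L)^2},
\]
and $V_\eps=\Phi-U_{f_\eps}$.

For $0\leq L\leq\ell(R)$, the number $E_c(L)$ is the strict minimum of $\Psi_L$, and it is less than $\lim_{r\to\infty}\Phi$. On the support of $\phi_\eps$ we have $E-E_c(L)\leq C\eps$. Thus (A1) and (A2) hold for small $\eps$, with $E^*$ independent of $\eps$.

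Let $v_c(x)=\Omega(r)(-x_2,x_1)$. For $L\in\supp A$ the function $E-E_c(L)$ is nonnegative, and it vanishes only where $v=v_c(x)$ and $r<R$. By compactness the support of $f_\eps$ approaches this set as $\eps\to0$, which gives (A3).

At $v=v_c(x)$ the $v$-gradient of $E-E_c(L)$ vanishes. In the radial and tangential directions its $v$-Hessian is diagonal, with entries $1$ and $1-r^2E_c''=\gamma^2$. Therefore $s\geq c|u|^2$ on the support of $f_\eps$. Moreover, $s\to|u|^2/2$ and $L\to\ell(r)$, uniformly for $r\leq R$ and bounded $u$. So $m_\eps\leq Ce^{-c|u|^2}$, and $m_\eps\to(A/\gamma)e^{-|u|^2/2}=\Sigma\sigma^{-2}G$ in the same sense. This proves (C2). Since $\rho_{f_\eps}=O(\eps)$, also $U_{f_\eps}=O(\eps)$.
\prfe

We now fix a cool family and denote the quantities in (\ref{Lambda}) by $\A_\eps$ and $\Lambda_\eps$. By Lemma~\ref{bounds} and (C2),
\begin{equation}\label{two}
\A_\eps(\psi)\leq C\eps^{-1}\|\psi\|_{L^2(B_R)}^2,\qquad \A_\eps(\psi)\leq C\eps\|\nabla\psi\|_2^2 .
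\end{equation}
Let $a=\sigma/\kappa$, extended as a constant for $r\geq R$. Let $b=b(u,\theta)\in\R^2$ be the vector with radial and tangential components
\[
u_1\sin\theta+u_2(1-\cos\theta),\qquad u_2\sin\theta-u_1(1-\cos\theta).
\]
Then $|b|^2=2(1-\cos\theta)|u|^2$. The following form of the epicyclic approximation is uniform up to the center of the disc.

\begin{lemma}\label{epi}
Let $N>0$. Let $X(t)$ be the position along the characteristic starting at $(x,v)$, where $f_\eps(x,v)>0$ and $|u|\leq N$, and let $T$ be its period from Lemma~\ref{orbits}. Then, uniformly in $(x,v)$ and $\theta\in[0,2\pi]$,
\[
\bigl|X(\theta T/2\pi)\bigr|=|x+\eps a(r)\,b(u,\theta)|+o(\eps).
\]
\end{lemma}

\prf
By (\ref{yeq}) and Sturm's comparison theorem, $2\pi/T$ lies between the extreme values of $\kappa_\eps$ along the orbit. In particular, $T$ is bounded. We compare the orbit with the circular one through $x$. Both stay in $\overline B_R$, and Gronwall's lemma gives $|X(t)|=r+O(\eps)$ on $[0,T]$. Hence $\kappa_\eps(|X(t)|)=\kappa+o(1)$ and $T=2\pi/\kappa+o(1)$, where $\kappa=\kappa(r)$.

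Put $\omega=\eps(r+\eps)$. The initial data for (\ref{yeq}) are $y(0)=\eps r\sigma u_1$ and
\[
\dot y(0)=|v|^2-r^2\Omega_\eps^2=\eps r\sigma\kappa u_2+\eps^2\sigma^2|u|^2+o(\omega).
\]
Here we used that $\Omega_\eps\to\Omega$ uniformly, and that $\eps^2(\gamma^{-2}-1)=o(\omega)$ uniformly in $r$ because $\gamma(0)=1$. Both data are $O(\omega)$, so
\[
y(t)=y(0)\cos\kappa t+\kappa^{-1}\dot y(0)\sin\kappa t+o(\omega),\qquad0\leq t\leq T .
\]
Since $\frac d{dt}|X|^2=2y$, integration yields
\[
|X(\theta T/2\pi)|^2=r^2+2\eps a\,x\cdot b+\eps^2a^2|b|^2+o(\omega)=|x+\eps ab|^2+o(\omega).
\]
Both $|X|$ and $|x+\eps ab|$ equal $r+O(\eps)$. If $r\geq C'\eps$ with $C'$ large, their sum is at least $r$, and we divide by it. If $r\leq C'\eps$, we use that $|p-q|^2\leq|p^2-q^2|$ for $p,q\geq0$.
\prfe

For $x_0\in\R^2$ we define the operator
\[
P_{\eps,x_0}\psi(x)=\frac{\Sigma}{\sigma^2}(x_0)\int\!\int_0^{2\pi}\bigl(\psi(x)-\psi(x+\eps a(x_0)b)\bigr)\frac{d\theta}{2\pi}\,G(u)\,du .
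\]
For fixed $\theta$ the vector $b$ is an isotropic Gaussian with variance $2(1-\cos\theta)$ in each component, whichever frame is used. So $P_{\eps,x_0}$ is a convolution operator. Its multiplier is $p(x_0,\eps|k|)$, where
\[
p(\cdot,\xi)=\frac{\Sigma}{\sigma^2}\int_0^{2\pi}\Bigl(1-e^{-a^2\xi^2(1-\cos\theta)}\Bigr)\frac{d\theta}{2\pi}
=\frac{\Sigma}{\sigma^2}\Bigl(1-e^{-a^2\xi^2}I_0(a^2\xi^2)\Bigr).
\]
By the definition of $c_T$,
\begin{equation}\label{symbol}
\max_{\xi>0}\frac{2\pi\,p(x_0,\xi)}{\xi}=\frac1{Q(|x_0|)} .
\end{equation}

\begin{lemma}\label{form}
Let $\psi=\psi_\eps\in C^1(\R^2)$ be radial. Suppose that there are functions $\psi^\sharp$ with $\|\psi^\sharp\|^2_{L^2(B_R)}\leq C\eps$ such that
\begin{equation}\label{peetre}
|\psi(x+z)|+\eps|\nabla\psi(x+z)|\leq(1+|z|/\eps)^3\psi^\sharp(x),\qquad x\in B_R,\ z\in\R^2 .
\end{equation}
Then
\[
\A_\eps(\psi)=\frac1\eps\int_{B_R}\psi(x)\,(P_{\eps,x}\psi)(x)\,dx+o(1).
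\]
\end{lemma}

\prf
We have
\[
\A_\eps(\psi)=\frac1\eps\int_{B_R}\!\int m_\eps\,\psi\,(\psi-\Pi\psi)\,du\,dx,
\]
and $\A_\eps(\psi)\leq C$ by (\ref{two}). By the Cauchy-Schwarz inequality and (C2), the region $|u|>N$ contributes at most $CN^{-2}$. Since $\psi$ is radial, Lemmas~\ref{orbits} and~\ref{epi} together with (\ref{peetre}) show that for $|u|\leq N$ and $m_\eps>0$,
\[
\Pi\psi=\int_0^{2\pi}\psi(x+\eps ab)\,\frac{d\theta}{2\pi}+o(1)\,\psi^\sharp(x).
\]
We insert this and replace $m_\eps$ by $\Sigma\sigma^{-2}G$. By (\ref{peetre}) and (C2) the total error is $o(1)\,\eps^{-1}\|\psi^\sharp\|^2_{L^2(B_R)}=o(1)$. Restoring the region $|u|>N$ in the Gaussian integral costs at most $C\int_{|u|>N}(1+|u|)^3G\,du$. We let first $\eps\to0$ and then $N\to\infty$.
\prfe

\begin{theorem}[Toomre's criterion]\label{main}
For every cool family,
\[
\lim_{\eps\to0}\Lambda_\eps=\max_{0\leq r\leq R}\frac1{Q(r)} .
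\]
Hence the following holds for all sufficiently small $\eps$.
\begin{itemize}
\item[(a)] If $Q(r)>1$ for all $r$, then $f_\eps$ is nonlinearly stable against axially symmetric perturbations, in the sense of Theorem~\ref{stab}.
\item[(b)] If $Q(r)<1$ for some $r$, then $f_\eps$ has an axially symmetric growing mode. If $f_\eps$ is smooth, it is nonlinearly unstable, in the sense of Theorem~\ref{instab}.
\end{itemize}
\end{theorem}

\prf
Only the limit needs to be proved. Let $\Lambda_0=\max1/Q$.

\smallskip\noindent{\em Proof of the upper bound:}
Fix $0<\delta<1$. We split a maximizer in (\ref{Lambda}) into three radial parts, with Fourier transforms supported in $|k|<\delta/\eps$, in $\delta/\eps\leq|k|\leq1/(\delta\eps)$, and in $|k|>1/(\delta\eps)$. By (\ref{two}), $\A_\eps\leq C\delta$ on the first and on the last part, with $C$ independent of $\delta$. Let $\psi$ denote the middle part. Since $\sqrt{\A_\eps}$ is a seminorm,
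\begin{equation}\label{mid}
\sqrt{\Lambda_\eps}\leq\sqrt{\A_\eps(\psi)}+C\sqrt\delta,\qquad\|\psi\|_\X\leq1,\qquad\|\psi\|_2^2\leq2\pi\eps/\delta .
\end{equation}
We can write $\psi=\psi*\eps^{-2}\vartheta(\cdot/\eps)$ with a Schwartz function $\vartheta$ which depends only on $\delta$. Therefore Lemma~\ref{form} applies with
\[
\psi^\sharp=C_\delta\,|\psi|*\eps^{-2}(1+|\cdot|/\eps)^{-3}.
\]

Given $\eta>0$, choose smooth functions $\chi_0,\ldots,\chi_J$ with $\sum\chi_j^2=1$ as follows. The function $\chi_0$ vanishes on $B_R$. For $j\geq1$ the support of $\chi_j$ is compact, and $\Sigma/\sigma^2$ and $a$ oscillate by at most $\eta$ on it. Pick $x_j\in\supp\chi_j$ and let $P_j=P_{\eps,x_j}$. By (\ref{peetre}),
\[
|(P_{\eps,x}\psi)(x)-P_j\psi(x)|\leq C\eta\,\psi^\sharp(x),\qquad x\in B_R\cap\supp\chi_j .
\]
This also holds outside $B_R$, where $P_{\eps,x}=0$, because the present $\psi^\sharp$ satisfies (\ref{peetre}) for all $x$ and $\|\psi^\sharp\|_2^2\leq C_\delta\eps$.

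The operator $P_j$ is convolution with a measure whose first absolute moment is $O(\eps)$. So its commutator with $\chi_j$ has norm $O(\eps)$ on $L^2$. Using Lemma~\ref{form} and then (\ref{symbol}), we find
\begin{align*}
\A_\eps(\psi)&\leq\frac1\eps\sum_{j\geq1}\int\chi_j\psi\,P_j(\chi_j\psi)\,dx+C_\delta\eta+o(1)\\
&\leq\Lambda_0\sum_{j\geq0}\|\chi_j\psi\|_\X^2+C_\delta\eta+o(1).
\end{align*}
Here the norm of $\X$ is applied to non-radial functions as well. Its square is a constant $c$ times $\iint|\psi(x)-\psi(x')|^2|x-x'|^{-3}dx\,dx'$. Expanding the square gives the localization formula, cf.\ \cite{LY},
\[
\sum_j\|\chi_j\psi\|_\X^2=\|\psi\|_\X^2+c\iint\frac{\sum_j(\chi_j(x)-\chi_j(x'))^2}{|x-x'|^3}\,\psi(x)\psi(x')\,dx\,dx' .
\]
The kernel is bounded by a multiple of $\min\{|x-x'|^{-1},|x-x'|^{-3}\}$, which is integrable over $\R^2$. So the last term is $O(\|\psi\|_2^2)=o(1)$. We insert this into (\ref{mid}) and let $\eps$, $\eta$, and $\delta$ tend to zero in this order. This gives $\limsup\Lambda_\eps\leq\Lambda_0$.

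\smallskip\noindent{\em Proof of the lower bound:}
Let $0\neq\chi\in C_c^\infty(]0,R[)$, $\xi>0$, and
\[
\psi=\sqrt\eps\,\chi(r)\cos(\xi r/\eps).
\]
Then (\ref{peetre}) holds with $\psi^\sharp=C\sqrt\eps$. On the support of $\chi$ we have $|x+\eps ab|=r+\eps a\,b\cdot x/r+O(\eps^2|b|^2)$. Since the law of $b$ is symmetric, it follows that $(P_{\eps,x}\psi)(x)=p(x,\xi)\psi(x)+o(\sqrt\eps)$ there. By Lemma~\ref{form},
\[
\A_\eps(\psi)\to\frac12\int p(x,\xi)\chi^2dx,
\]
while
\[
\|\psi\|_\X^2\leq\frac1{2\pi}\|\psi\|_2\|\nabla\psi\|_2\to\frac\xi{4\pi}\int\chi^2dx .
\]
We concentrate $\chi$ at a radius $r_0\in\,]0,R[$ and maximize over $\xi$. By (\ref{symbol}), $\liminf\Lambda_\eps\geq1/Q(r_0)$. Since $1/Q$ is continuous on $[0,R]$, it follows that $\liminf\Lambda_\eps\geq\Lambda_0$.
\prfe

\end{document}
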